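\documentclass[11pt]{article}

\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[authoryear,round]{natbib}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\def\bbE{\mathbb{E}}
\def\bbI{\mathbb{I}}
\def\bbP{\mathbb{P}}
\def\bbQ{\mathbb{Q}}
\def\bbR{\mathbb{R}}
\def\bbT{\mathbb{T}}
\def\bbZ{\mathbb{Z}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\ve{\varepsilon}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\ip}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Separating times for the spatial Wright--Fisher model and the exact range of Dawson's Girsanov theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
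\maketitle

\begin{abstract}
The stochastic heat equation with Wright--Fisher noise is the basic model for an allele frequency in a one-dimensional habitat. To compare two hypotheses about mutation and selection by likelihood, one must know whether their path measures are equivalent. Dawson's Girsanov theorem gives a sufficient condition. We find the necessary and sufficient condition, for any two bounded measurable drifts for which the equation on the circle is well posed. The measures are locally equivalent if and only if the difference $h$ of the drifts vanishes at $0$ and $1$ and $\int_0^1 h(y)^2[y(1-y)]^{2\lambda_0-3}\dd y<\infty$, where $-\lambda_0\approx-0.888$ is the leading eigenvalue of a killed Ornstein--Uhlenbeck operator. The critical H\"older exponent is therefore $1-\lambda_0$ rather than $1/2$. When the condition fails at an endpoint, the measures separate at the first instant at which the solution touches that endpoint anywhere in space, and no mutation rate is large enough to prevent this. The proof rests on a zero-one law of Engelbert--Schmidt type for the equation. As an application, positive mutation rates of any size can be recovered without error in finite time.
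\end{abstract}

\section{Introduction}
Let $u_t(x)\in[0,1]$ be the frequency of an allele at time $t$ and position $x$ on the circle $\bbT=\bbR/\bbZ$, and suppose that it solves the stochastic partial differential equation
\begin{align}\label{eq:SPDE}
\partial_tu&=\tfrac12\partial_x^2u+b(u)+\sigma(u)\dot W,&\sigma(y)&=\sqrt{y(1-y)},
\end{align}
where $\dot W$ is space-time white noise. The Laplacian describes migration, the drift $b$ describes mutation and selection, and the noise describes random reproduction. This is the continuum stepping stone model of \citet{shiga}; for $b(y)=y(1-y)$ it is the stochastic Fisher--KPP equation. Two candidate drifts $b_0,b_1$ give two path measures $\bbP_0,\bbP_1$, and a likelihood ratio between them exists only while one is absolutely continuous with respect to the other. Our aim is to determine how long that lasts.

Without space the answer is known. \citet{CU06} introduced the \emph{separating time}, at which two measures pass from equivalence to singularity, and \citet{CU26} computed it for general one-dimensional diffusions. \citet{jenkins} treated the Wright--Fisher diffusion with drift
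\begin{equation}\label{eq:drift}
b_\theta(y)=\tfrac12\left[\alpha(1-y)-\beta y+\gamma y(1-y)\eta(y)\right],\qquad\theta=(\alpha,\beta,\gamma)\in[0,\infty)^2\times\bbR,
\end{equation}
where $\eta\not\equiv0$ is Lipschitz. Two such measures separate in finite time when the path reaches an endpoint at which the mutation parameters disagree, and the endpoint $0$ can be reached only if $\alpha<1$. These results rest on the scale function and speed measure, which \eqref{eq:SPDE} does not have. Projection arguments, as in \citet{criens} and in Jenkins's discussion of the Fleming--Viot process, do not help either, since neither $u_t(x)$ nor the spatial mean is a diffusion.

For \eqref{eq:SPDE} the available result is a sufficient condition. Write $h=b_1-b_0$. The Girsanov theorem of \citet{dawson} gives local equivalence if $|h|\le C\sigma$, so that $h$ vanishes at the endpoints with H\"older exponent $1/2$. This is the hypothesis under which \citet{MMR} study the speed of random fronts. Well-posedness has since been extended far beyond it by duality \citep{BMS,KT}, but duality does not compare the resulting laws. One might guess that $1/2$ is the true threshold, or that every positive exponent is enough, as it is for the neutral model without space. Both guesses are wrong.

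To state the answer, let $F$ be the positive even solution of
\begin{equation}\label{eq:F}
\tfrac12F''+\tfrac12zF'+F-\tfrac12F^2=0,\qquad z^2F(z)\to0\text{ as }|z|\to\infty,
\end{equation}
and let $-\lambda_0$ be the largest eigenvalue of $\frac12\partial_z^2-\frac12z\partial_z-F$ in $L^2(e^{-z^2/2}\dd z)$. This number was introduced by \citet{MMP}, who proved that $\frac12<\lambda_0<1$ and that it governs the boundary of the zero set of super-Brownian motion. A numerical estimate of P.~Zhu, reported by \citet{HP}, is $\lambda_0\approx0.888$. Put
\[
\kappa=2\lambda_0-1\in(0,1).
\]
We prove that $\bbP_0$ and $\bbP_1$ are locally equivalent if and only if
\begin{equation}\label{eq:test}
h(0)=h(1)=0\qquad\text{and}\qquad\int_0^1h(y)^2[y(1-y)]^{\kappa-2}\dd y<\infty,
\end{equation}
and we find the separating time when \eqref{eq:test} fails. No continuity or monotonicity of the drifts is assumed. Three consequences stand out.
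\begin{itemize}
\item The drift $y^q(1-y)$ can be removed by a change of measure if and only if $q>1-\lambda_0\approx0.112$.
\item There is no entrance boundary. Whatever the mutation rates, the solution touches each endpoint arbitrarily soon with positive probability, and the test \eqref{eq:test} depends only on the difference of the drifts.
\item A single zero is enough. If \eqref{eq:test} fails at $0$, the measures separate at the first positive time at which $u$ vanishes at some point.
\end{itemize}

Near the boundary \citet{jenkins} compares the diffusion with a squared Bessel process. Its spatial counterpart is super-Brownian motion, whose density at a point lies in $(0,y]$ with probability of order $y^\kappa$ \citep{MMP} and has a boundary local time \citep{hughes,HP}. Those results depend on the branching property. They cannot be carried over to \eqref{eq:SPDE} by a change of measure, since the noise coefficients differ and the drift is exactly what we may be unable to remove. Instead we use solutions of the log-Laplace equation as test functions, a device familiar from the study of supports and interfaces \citep[e.g.][]{tribe}, and show that the errors leave the exponent unchanged. We then sharpen this to a statement about densities, as measurable drifts require, and turn a divergent expectation into almost sure divergence immediately after the first zero. We do not treat the whole line, where spatial infinity is a further source of singularity.

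Section~\ref{sec:prelim} fixes notation and reduces the problem to the finiteness of an additive functional. Section~\ref{sec:main} states the main theorem and derives it from the zero-one law, which is proved in Section~\ref{sec:boundary}. Section~\ref{sec:inference} concerns estimation. Three technical proofs are left to the appendices.

\section{Notation and preliminaries}\label{sec:prelim}
\subsection{The model}
Let $\Omega=C([0,\infty)\times\bbT,[0,1])$, with coordinate field $u$, right-continuous canonical filtration $(\cF_t)$, and $\cF_\infty=\bigvee_t\cF_t$. Write $\ip{v,\phi}=\int_\bbT v\phi$ and $m_t=\ip{u_t,1}$. Functions on $\bbT$ are identified with periodic functions on $\bbR$. Let $p_t$ be the centred Gaussian density of variance $t$, let $q_t$ be its periodisation, and let $P_t$ be the heat semigroup. Note that $q_t\le2t^{-1/2}$ for $t\le1$.

A \emph{solution} with drift $b$ is a probability measure on $\Omega$ under which, for $\phi\in C^2(\bbT)$,
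\[
M^b_t(\phi)=\ip{u_t,\phi}-\ip{u_0,\phi}-\int_0^t\left[\tfrac12\ip{u_s,\phi''}+\ip{b(u_s),\phi}\right]\dd s
\]
is a martingale with quadratic variation $\int_0^t\ip{\sigma^2(u_s),\phi^2}\dd s$.
\begin{definition}
A bounded Borel function $b$ with $b(0)\ge0\ge b(1)$ is \emph{admissible} if there is exactly one solution with drift $b$ from each initial profile.
\end{definition}
By \citet[Thm.~1.1]{KT}, every Borel function with $-Cy\le b(y)\le C(1-y)$ for some $C$ is admissible. This includes \eqref{eq:drift}. All drifts below are admissible and initial profiles are deterministic. When only one drift is involved we write $\bbP$ for its solution. Unless otherwise indicated, constants $c,C>0$ depend only on $B=\sup|b|$; in particular they do not depend on the initial profile. Since $1-u$ solves an equation of the same type, each statement about the endpoint $0$ has a mirror image at $1$.

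We use some standard facts. Uniqueness implies the strong Markov property. It also implies that the $M^b(\phi)$ generate all martingales, which are therefore continuous \citep[Thm.~11.2]{jacod}. On an extension of the space $\dd M^b=\sigma(u)\dd W$, and $u$ satisfies the mild form of \eqref{eq:SPDE}. The field $u_t-P_tu_0$ is locally H\"older continuous of order $1/5$, with moments of the H\"older norm bounded uniformly in $u_0$ \citep{walsh}.

The next lemma says that local averages fluctuate less when they are small.
\begin{lemma}\label{lem:conc}
Fix $x\in\bbT$ and $0<\rho\le t\wedge1$, and let $X_s=P_{t-s}u_s(x)$ for $s\in[t-\rho,t]$. Then $X$ is a continuous semimartingale with drift bounded by $B$, and
\begin{equation}\label{eq:QV}
\dd\ip{X}_s\le2(t-s)^{-1/2}X_s\dd s.
\end{equation}
For every stopping time $\tau$ with values in $[t-\rho,t]$ and every $k\ge0$,
\[
\bbP\Big(\sup_{\tau\le s\le t}\big|\sqrt{X_s}-\sqrt{X_\tau}\big|\ge k\rho^{1/4}\,\Big|\,\cF_\tau\Big)\le Ce^{-ck^2}.
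\]
\end{lemma}
\begin{proof}
By the mild form, the drift is $P_{t-s}b(u_s)(x)$ and the rate of quadratic variation is $\ip{\sigma^2(u_s),q_{t-s}(x-\cdot)^2}$. This gives \eqref{eq:QV}. By It\^o's formula, $(X+\sqrt\rho)^{1/2}$ is the sum of a process of total variation at most $C\rho^{1/4}$ and a martingale with quadratic variation at most $\sqrt\rho$. It differs from $\sqrt X$ by at most $\rho^{1/4}$. Apply the exponential martingale inequality.
\end{proof}

\subsection{Separating times and the Radon--Nikodym derivative}
Let $\bbP_0,\bbP_1$ be the solutions with drifts $b_0,b_1$ and a common initial profile. Write $\bbP_i^\tau$ for the restriction of $\bbP_i$ to $\cF_\tau$, and adjoin to $[0,\infty]$ a point $\delta>\infty$, meaning ``never''. By \citet[Thm.~2.1]{CU06} there is an extended stopping time $S$, unique almost surely under both measures, such that for every stopping time $\tau$,
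\[
\bbP_0^\tau\sim\bbP_1^\tau\text{ on }\{\tau<S\},\qquad\bbP_0^\tau\perp\bbP_1^\tau\text{ on }\{\tau\ge S\}.
\]
This is the \emph{separating time}. For a Borel function $f:[0,1]\to[0,\infty]$ put
\[
A_t(f)=\int_0^t\!\!\int_\bbT f(u_s(x))\dd x\dd s,
\]
and let $H_t=A_t(h^2/\sigma^2)$, where $0/0=0$ and $c/0=\infty$. Put $R=\inf\{t:H_t=\infty\}$ and
\begin{equation}\label{eq:Z}
Z_t=\exp\Big(\int_0^t\!\!\int_\bbT\frac{h}{\sigma^2}(u)\dd M^{b_0}-\frac12H_t\Big),\qquad t<R.
\end{equation}
For bounded $g$, the integral $\int_0^t\!\int g(u)\dd M^b$ can be computed from the path without knowing the true drift. Indeed, replace the integrand on $(j/n,(j+1)/n]$ by the smooth function $nP_{1/n}\int_{(j-1)/n}^{j/n}g(u_s)\dd s$, $j\ge1$. These step processes converge boundedly to $g(u)$ in $L^2([0,t]\times\bbT)$, so their elementary integrals converge in probability under every solution.

The following is a version of a classical criterion \citep[cf.][Ch.~IV]{JS}. We include a proof because $\sigma$ vanishes and $H$ may jump to infinity.
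\begin{proposition}\label{prop:abstract}
Almost surely under both measures, $S=R$ on $\{H_\infty=\infty\}$ and $S=\delta$ on $\{H_\infty<\infty\}$. On $\{t<R\}$ we have $\dd\bbP_1^t/\dd\bbP_0^t=Z_t$.
\end{proposition}
\begin{proof}
Let $R_n=\inf\{t:H_t\ge n\}$. Since $H$ is left-continuous, $H_{R_n}\le n$. Hence the exponential in \eqref{eq:Z}, stopped at $R_n$, is a uniformly integrable $\bbP_0$-martingale, and weighting by it changes the drift to $b_1$ until $R_n$. Continue from $u_{R_n}$ with the solution for $b_1$. By uniqueness the resulting process has law $\bbP_1$. Letting $n\to\infty$ gives $\bbP_1(D)\ge\bbE_0[Z_t;D]$ for $D\in\cF_t$ with $D\subseteq\{t<R\}$. Exchanging the drifts gives $\bbP_0(D)\ge\bbE_1[Z_t^{-1};D]$. This proves equivalence on $\{t<R\}$, with density $Z_t$. The same argument on $\{R_n=\infty\}$ proves $\bbP_0\sim\bbP_1$ on $\{H_\infty<\infty\}$.

Now fix $t\in[0,\infty]$, let $g_n=\operatorname{sgn}(h)\,(n\wedge(|h|/\sigma^2))$, and set
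\begin{equation}\label{eq:stat}
\Xi_n=\int_0^{t\wedge n}\!\!\int_\bbT g_n(u)\dd M^{b_0},\qquad K_n=A_{t\wedge n}(g_nh)\uparrow H_t.
\end{equation}
Under the solution $\bbP_\vartheta$ with drift $b_0+\vartheta h$, the variable $\Xi_n-\vartheta K_n$ is the terminal value of a continuous martingale. Its quadratic variation is at most $K_n$, since $g_n^2\sigma^2\le g_nh$. Therefore
\begin{equation}\label{eq:testerror}
\bbP_\vartheta(|\Xi_n-\vartheta K_n|\ge\ve K_n,\ K_n\ge k)\le2e^{-\ve^2k/2}.
\end{equation}
Take $\ve=1/2$ and $\vartheta\in\{0,1\}$. The measure $\bbP_0^t\wedge\bbP_1^t$ then gives mass at most $4e^{-k/8}$ to $\{K_n\ge k\}$. Letting $n\to\infty$ and then $k\to\infty$ shows that $\bbP_0^t\perp\bbP_1^t$ on $\{H_t=\infty\}$. The two conclusions, for rational $t$ and for $t=\infty$, identify $S$.
\end{proof}

\section{Separating time of the spatial Wright--Fisher model}\label{sec:main}
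From now on, except where we allow any initial profile, we assume $0<m_0<1$, so that both alleles are initially present. For $e\in\{0,1\}$ let
\[
T_e=\inf\{t>0:u_t(x)=e\text{ for some }x\in\bbT\}.
\]
\begin{definition}
The endpoint $e\in\{0,1\}$ is \emph{non-separating} if
\[
h(e)=0\qquad\text{and}\qquad\int_{|y-e|\le1/2}h(y)^2|y-e|^{\kappa-2}\dd y<\infty,
\]
where $y$ ranges over $(0,1)$. Otherwise it is \emph{separating}. We write $\cE$ for the set of separating endpoints and $T=\min_{e\in\cE}T_e$, with $\min\emptyset=\infty$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $b_0$ and $b_1$ be admissible.
\begin{enumerate}[(i)]
\item Almost surely under both measures, $S\wedge\infty=T$. Thus, for every finite $t$, we have $\bbP_0^t\sim\bbP_1^t$ on $\{t<T\}$, with density \eqref{eq:Z}, and $\bbP_0^t\perp\bbP_1^t$ on $\{t\ge T\}$.
\item The following are equivalent:
\begin{enumerate}[(a)]
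\item $\cE=\emptyset$, that is, \eqref{eq:test} holds;
\item $\bbP_0^t\sim\bbP_1^t$ for every finite $t$;
\item $\bbP_1^t\ll\bbP_0^t$ for some $t>0$;
\item Novikov's condition $\bbE_0[e^{H_t/2}]<\infty$ holds for every finite $t$.
\end{enumerate}
\item Suppose that $b_0\ne b_1$ are Lipschitz. The following hold $\bbP_1$-almost surely. If $b_1(0)b_1(1)\ne0$ then $S=T$, and this is finite unless $\cE=\emptyset$. If $b_1(0)b_1(1)=0$ then $S=\delta$ on $\{T=\infty\}$.
\end{enumerate}
\end{theorem}

Table~\ref{tab:S} gives the result for the drift \eqref{eq:drift}. In contrast to the corresponding table of \citet{jenkins}, the value $1$ of a mutation parameter plays no role.

\begin{table}[ht]
\caption{\label{tab:S}The separating time under $\bbP_1$ for drifts \eqref{eq:drift} with $\theta_0\ne\theta_1$. Here $\overline T_e$ equals $T_e$ if this is finite and $\delta$ otherwise.}
\centering
\begin{tabular}{lccc}
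\hline
Mutation parameters&$\cE$&$S$ if $\alpha_1\beta_1>0$&$S$ if $\alpha_1\beta_1=0$\\
\hline
$\alpha_0=\alpha_1$, $\beta_0=\beta_1$&$\emptyset$&$\infty$&$\delta$\\
$\alpha_0\ne\alpha_1$, $\beta_0=\beta_1$&$\{0\}$&$T_0$&$\overline T_0$\\
$\alpha_0=\alpha_1$, $\beta_0\ne\beta_1$&$\{1\}$&$T_1$&$\overline T_1$\\
$\alpha_0\ne\alpha_1$, $\beta_0\ne\beta_1$&$\{0,1\}$&$T_0\wedge T_1$&$T_0\wedge T_1$\\
\hline
\end{tabular}
\end{table}

\begin{remark}
The Lipschitz assumption in (iii) is used only for the statements about an infinite horizon. For other drifts, the choice between $S=\infty$ and $S=\delta$ on $\{T=\infty\}$ is made by $H_\infty$, as in Proposition~\ref{prop:abstract}, and we do not make it more explicit.
\end{remark}

The main step is the following zero-one law. It takes the place of the occupation times formula for a diffusion.
\begin{theorem}\label{thm:01}
Let $b$ be admissible, and let $f:[0,1]\to[0,\infty]$ be Borel and vanish on $(1/2,1]$.
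\begin{enumerate}[(i)]
\item If $f(0)=0$ and $\int_0^1f(y)y^{\kappa-1}\dd y<\infty$, then $\bbE[e^{kA_t(f)}]<\infty$ for all finite $k$ and $t$.
\item If $f(0)=\infty$, or if $\int_0^\ve f(y)y^{\kappa-1}\dd y=\infty$ for every $\ve>0$, then $A_t(f)=\infty$ almost surely on $\{T_0<t\}$.
\item If $f(y)\le C/y$ for all $y\in(0,1]$, then $A_t(f)<\infty$ almost surely on $\{t<T_0\}$.
\end{enumerate}
\end{theorem}

We also need a substitute for Feller's boundary classification.
\begin{lemma}\label{lem:feller}
Let $b$ be admissible.
\begin{enumerate}[(a)]
\item $\bbP(T_e<t)>0$ for $e\in\{0,1\}$ and every $t>0$.
\item If $b$ is Lipschitz and $b(0)b(1)=0$, then almost surely there is $e\in\{0,1\}$ with $u_t\equiv e$ for all large $t$.
\item If $b$ is Lipschitz and $b(0)b(1)\ne0$, then $T_0\vee T_1<\infty$ almost surely. Moreover $A_\infty(f)=\infty$ almost surely for each $f\ge0$ which is continuous and not identically zero on $(0,1)$.
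\end{enumerate}
\end{lemma}
\begin{proof}
See Appendix~\ref{app:feller}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Split $h^2/\sigma^2=f_0+f_1$ into its restrictions to $[0,1/2]$ and $(1/2,1]$. Since $h$ is bounded, $f_e(y)\le C/|y-e|$. Apply Theorem~\ref{thm:01} and its mirror image under either measure. If $e\notin\cE$, then $A_t(f_e)$ has all exponential moments for each finite $t$. If $e\in\cE$, then $A_t(f_e)$ is finite for $t<T_e$ and infinite for $t>T_e$. Hence $R=T$, and (i) follows from Proposition~\ref{prop:abstract}.

In (ii), statement (a) implies (b) and (c) by (i), and implies (d) by the Cauchy--Schwarz inequality. If $\cE\ne\emptyset$, then $\{T<t\}$ has positive probability under both measures for every $t>0$, by Lemma~\ref{lem:feller}(a). So (b), (c) and (d) all fail.

For (iii), if $b_1(0)b_1(1)\neq0$ then Lemma~\ref{lem:feller}(c) gives $H_\infty=\infty$ and $T_0\vee T_1<\infty$. Otherwise $u_t\equiv e$ from some finite time on, by Lemma~\ref{lem:feller}(b). On $\{T=\infty\}$ this endpoint is non-separating, so $h(e)=0$ and $H$ is eventually constant and finite.
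\end{proof}

\section{Behaviour near the boundary}\label{sec:boundary}
This section proves Theorem~\ref{thm:01}. Write $\ell(r)=1+\log(1/r)$ for $0<r\le1$, and $\widetilde p_r(z)=(1+z^2/r)p_r(z)$, so that $\widetilde p_r\le Cp_{2r}$. Separating the regions $z^2\le20r\ell(r)$ and $z^2>20r\ell(r)$ gives
\begin{equation}\label{eq:tail}
\sum_{j\in\bbZ}\widetilde p_{r+\rho}(z+j)\le C\ell(r)q_r(z)+Cr^2,\qquad0\le\rho\le r/\ell(r).
\end{equation}

\subsection{Comparison with super-Brownian motion}
Let $V^\lambda$ and $\Psi^{\lambda,\rho}$ be the solutions on $\bbR$ of
\begin{align*}
\partial_rV&=\tfrac12V''-\tfrac12V^2,&V_0&=\lambda p_0,\\
\partial_r\Psi&=\tfrac12\Psi''-V^\lambda\Psi,&\Psi_0&=\lambda^{1+\kappa}p_\rho,
\end{align*}
where $p_0$ is the unit mass at $0$. The first is the log-Laplace equation of super-Brownian motion and the second is its linearisation. As $\lambda\uparrow\infty$, $V^\lambda_r(z)$ increases to $V_r^\infty(z)=r^{-1}F(z/\sqrt r)$ \citep{BPT,KP}.

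\begin{lemma}\label{lem:PDE}
Let $1\le\lambda<\infty$, $0<r\le1$, $0\le\rho\le\lambda^{-2}$, and $\bar r=r+\lambda^{-2}$. Then
\begin{gather*}
c\bar r^{-1/2}p_r\le V^\lambda_r\le C\bar r^{-1/2}\widetilde p_r,\qquad|\partial_zV_r^\infty|\le Cr^{-1}\widetilde p_r,\\
0\le\Psi_r^{\lambda,\rho}\le C\bar r^{-(1+\kappa)/2}\widetilde p_{r+\rho}.
\end{gather*}
As $\lambda\to\infty$, $\Psi_r^{\lambda,0}$ converges in $L^1(\bbR)$ to a function $\Psi_r^\infty\ge cr^{-\kappa/2}V_r^\infty$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:PDE}.
\end{proof}

For a profile $v$, put $G_r(v,x)=\int_\bbR v(x+z)V_r^\infty(z)\dd z$.

\begin{proposition}\label{prop:laplace}
The following hold for any initial profile, $0<t\le1$ and $x\in\bbT$.
\begin{enumerate}[(a)]
\item $|\bbP(u_t(x)=0)-e^{-G_t(u_0,x)}|\le Ct^{1/4}$.
\item If $\lambda\ge1$ and $0\le\rho\le\lambda^{-2}\wedge(t/\ell(t))$, then
\[
\lambda^{1+\kappa}\,\bbE\big[P_\rho u_t(x)\,e^{-\lambda u_t(x)}\big]\le C\ell(t)(t+\lambda^{-2})^{-\kappa/2}.
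\]
\item For $\rho=0$ the left side converges as $\lambda\to\infty$. Write the limit as $\Gamma(1+\kappa)w(t,x)$. If $t\le c$ and $1\le G_t(u_0,x)\le2$, then $w(t,x)\ge ct^{-\kappa/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $x=0$ and write $r=t-s$. In this proof $V$ and $\Psi$ denote the periodisations of $V^\lambda_r$ and $\Psi^{\lambda,\rho}_r$. They satisfy
\[
\partial_rV=\tfrac12V''-\tfrac12(V^2-\epsilon_1),\qquad\partial_r\Psi=\tfrac12\Psi''-(V\Psi-\epsilon_2),
\]
where $\epsilon_1,\epsilon_2\ge0$ collect the products of distinct translates. By Lemma~\ref{lem:PDE}, $\ip{\epsilon_2,1}\le C\bar r^{-2}\sum_{j\ne0}p_{4r+2\rho}(j)\le C$, and likewise $\ip{\epsilon_1,1}\le C$. Put
\[
U_s=\ip{u_s,V},\qquad\Pi_s=\ip{u_s,\Psi},\qquad\varphi(s)=\bbE[\Pi_se^{-U_s}].
\]
As $s\uparrow t$, $U_s\to\lambda u_t(0)$ and $\Pi_s\to\lambda^{1+\kappa}P_\rho u_t(0)$, boundedly. Apply It\^o's formula with $\sigma^2(u)=u-u^2$. The part linear in $u$ cancels the nonlinear terms of the two equations. The drifts of $e^{-U}$ and $\Pi e^{-U}$ are therefore $-e^{-U}D_1$ and $e^{-U}(D_2-\Pi D_1)$, where
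\begin{align*}
D_1&=\ip{b(u),V}+\tfrac12\ip{u^2,V^2}-\tfrac12\ip{u,\epsilon_1},\\
D_2&=\ip{b(u),\Psi}+\ip{u^2,V\Psi}-\ip{u,\epsilon_2}.
\end{align*}

The terms in $u^2$ need care, because the bound $V\le C/r$ is not integrable. We claim that, with $\Lambda_s=C\ell(r)^2(r\wedge s)^{-1/2}$,
\begin{equation}\label{eq:key}
\bbE\big[(u_s(z)V(z)-\Lambda_s)_+\,e^{-U_s}\big]\le Cr^6,\qquad z\in\bbT.
\end{equation}
Let $r'=r\wedge s$ and $v=u_{s-r'}$. By Lemma~\ref{lem:conc}, outside an event of probability $Cr^7$,
\[
u_s(z)\le2P_{r'}v(z)+C\ell(r)\sqrt{r'},\qquad P_{r'+r}v(0)\le2P_ru_s(0)+C\ell(r)\sqrt r.
\]
The formula for the density of a Brownian bridge gives $q_{r'}(z'-z)q_r(z)\le C(r')^{-1/2}q_{r'+r}(z')$, so $P_{r'}v(z)q_r(z)\le C(r')^{-1/2}P_{r'+r}v(0)$. Together these yield
\[
u_s(z)q_r(z)\le C(r')^{-1/2}\big(P_ru_s(0)+\ell(r)\sqrt r\big).
\]
By Lemma~\ref{lem:PDE} and \eqref{eq:tail}, $V\le C\bar r^{-1/2}(\ell(r)q_r+r^2)$ and $U_s\ge c\bar r^{-1/2}P_ru_s(0)$. Hence
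\[
u_s(z)V(z)\le C\ell(r)(r')^{-1/2}(U_s+\ell(r)).
\]
If $U_s\le7\ell(r)$ this is at most $\Lambda_s$, and otherwise $e^{-U_s}\le r^7$. Since always $uV\le C/r$, we obtain \eqref{eq:key}.

Now use \eqref{eq:key} to replace one factor $uV$ by $\Lambda_s$ in each term containing $u^2$. The errors are bounded, because $U\le\ip{V,1}\le Cr^{-1/2}$ and $\Pi\le\ip{\Psi,1}\le Cr^{-(1+\kappa)/2}$. Also $\bbE[U\Pi e^{-U}]\le7\ell(r)\varphi(s)+Cr^5$. We find that $\bbE[e^{-U_s}|D_1|]\le C\Lambda_s$ and, for almost every $s$,
\begin{equation}\label{eq:gronwall}
|\varphi'(s)|\le C\ell(r)\Lambda_s\,\varphi(s)+C(r\wedge s)^{-(1+\kappa)/2}.
\end{equation}
Here $\int_0^t\ell(r)\Lambda_s\dd s\le Ct^{1/4}$. Integrating the first bound and letting $\lambda\to\infty$ proves (a). The last term of \eqref{eq:gronwall} is integrable because $\kappa<1$; this is why the drift cannot change the exponent. By Gronwall's inequality,
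\begin{equation}\label{eq:twosided}
c\varphi(0)-Ct^{(1-\kappa)/2}\le\varphi(s)\le C\varphi(0)+Ct^{(1-\kappa)/2},\qquad0\le s\le t.
\end{equation}
With $\bar t=t+\lambda^{-2}$, Lemma~\ref{lem:PDE} and \eqref{eq:tail} give
\[
\varphi(0)\le C\bar t^{-(1+\kappa)/2}\big(\ell(t)P_tu_0(0)+t^2\big)\exp\big(-c\bar t^{-1/2}P_tu_0(0)\big)\le C\ell(t)\bar t^{-\kappa/2},
\]
which proves (b).

Finally let $\rho=0$ and $\lambda\to\infty$. For each $s<t$, $\varphi(s)$ converges by Lemma~\ref{lem:PDE}. By \eqref{eq:gronwall} and \eqref{eq:twosided} the functions $\varphi$ are equicontinuous on $[0,t]$, so $\varphi(t)$ converges too. The limit of $\varphi(0)$ is at least $ct^{-\kappa/2}Ge^{-G}$, where $G=G_t(u_0,0)$. The lower bound in \eqref{eq:twosided} now gives (c).
\end{proof}

Since $f$ is merely measurable, we need these estimates for the density rather than the Laplace transform.
\begin{proposition}\label{prop:density}
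For any initial profile, $0<t\le1$ and $x\in\bbT$, the law of $u_t(x)$ restricted to $(0,1)$ has a continuous density $\pi_{t,x}$, and
\[
\pi_{t,x}(y)\le Ct^{-1/2}[y(1-y)]^{\kappa-1},\qquad\lim_{y\downarrow0}y^{1-\kappa}\pi_{t,x}(y)=w(t,x).
\]
\end{proposition}
\begin{proof}
See Appendix~\ref{app:density}.
\end{proof}
\begin{remark}
Without space, and with $\alpha>0$, the density behaves like $y^{\alpha-1}$ near $0$. In space the mutation parameter affects the atom at $0$ and the coefficient $w$, but the exponent is always $\kappa-1$.
\end{remark}

\subsection{The first zero}
It is conceivable that $u$ touches $0$ at an exceptional point and moves away again before any information accumulates. We now exclude this. Define the stopping time
\[
\zeta=\inf\Big\{t:\int_0^t\!\!\int_\bbT\bbI_{\{u_s(x)=0,\ m_s>0\}}\dd x\dd s>0\Big\}.
\]
Let $O_n$ be the open set of profiles $v$ such that $P_rv(x)<200\sqrt r$ for some $x\in\bbT$ and some $0<r<\ip{v,1}/n$. Taking $r=\ip{v,1}^2$ shows that
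\begin{equation}\label{eq:smallmass}
0<\ip{v,1}<1/n\quad\Longrightarrow\quad v\in O_n.
\end{equation}
The times $\tau_n=\inf\{t\ge0:u_t\in O_n\}$ increase to a limit $\tau$.

\begin{proposition}\label{prop:zero}
Almost surely $\tau=T_0=\zeta$. Moreover $\int_0^t\!\int_\bbT u_s(x)^{-1}\dd x\dd s<\infty$ almost surely on $\{t<T_0\}$.
\end{proposition}
\begin{proof}
Clearly $T_0\le\zeta$. We first show that $\tau\le T_0$. For $s<\tau_n$ we have $m_s\ge1/n$, by \eqref{eq:smallmass} and continuity, and therefore $P_ru_s\ge200\sqrt r$ for all $r\le n^{-2}$. Fix $t>0$, $x$ and $\lambda>0$. Let $\rho=t\wedge n^{-2}$, take $X$ as in Lemma~\ref{lem:conc}, and put $k(r)=(\lambda^{-1}+4\sqrt r)^{-1}$, so that $k'=-2r^{-1/2}k^2$. With $r=t-s$, \eqref{eq:QV} shows that the drift of $e^{-k(r)X_s}$, divided by its value, is at most
\[
-r^{-1/2}k^2X_s+Bk\le-200k^2+Bk,\qquad t-\rho\le s<t\wedge\tau_n.
\]
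Now $\int_0^\rho k\le1/2$ and $\int_0^\rho k^2\ge\frac1{25}\log(\lambda^2\rho)$. Optional stopping gives
\begin{equation}\label{eq:negative}
\bbE[e^{-\lambda u_t(x)};\,t<\tau_n]\le C(\lambda^2\rho)^{-8}.
\end{equation}
Take a grid of mesh $\lambda^{-6}$ in $[\ve,1/\ve]\times\bbT$. It has $O(\lambda^{12})$ points. By \eqref{eq:negative}, with probability $1-O(\lambda^{-4})$ we have $u>1/\lambda$ at every grid point with time coordinate less than $\tau_n$. H\"older continuity of order $1/5$ bounds the oscillation of $u$ on a cell by a random multiple of $\lambda^{-6/5}$. Letting $\lambda\to\infty$ and $\ve\downarrow0$, we see that $u$ has no zero in $(0,\tau_n)\times\bbT$. Thus $\tau\le T_0$.

Integrating \eqref{eq:negative} over $\lambda$, with the trivial bound $1$ for $\lambda^2\rho\le1$, gives $\bbE[u_t(x)^{-1};t<\tau_n]\le C(t\wedge n^{-2})^{-1/2}$. This is locally integrable in $t$. The last assertion will therefore follow once we show that $\zeta\le\tau$.

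Suppose the initial profile lies in $O_n$, with witnesses $x$ and $r<m_0/n$. For $r/8\le s\le r/4$ and $|x'-x|\le\sqrt r$, Lemma~\ref{lem:PDE} gives $G_s(u_0,x')\le Cr^{-1/2}P_ru_0(x)\le C$. For large $n$, Proposition~\ref{prop:laplace}(a) then gives $\bbP(u_s(x')=0)\ge2c$ throughout this box. So with probability at least $2c$ the zeros in the box have positive measure. The drift of $m$ is bounded by $B$, and its martingale part has variance at most $r(m_0+Br)$ at time $r$. By Doob's inequality, $m$ reaches $0$ by time $r$ with probability at most $C/n$. Hence $\bbP(\zeta\le1/n)\ge c$ for large $n$.

Apply this at the first multiple of $2^{-j}$ at which $u\in O_n$. As $O_n$ is open, these times decrease to $\tau_n$ as $j\to\infty$. So for all large $n$,
\begin{equation}\label{eq:hole}
\bbP(\zeta\le\tau_n+1/n\mid\cF_{\tau_n})\ge c\qquad\text{on }\{\tau_n<\infty\}.
\end{equation}
In particular $\bbP(\zeta>\tau+\ve\mid\cF_{\tau_n})\le1-c$ on $\{\tau<\infty\}$ when also $n>1/\ve$. All martingales are continuous, so the same bound holds with $\cF_\tau$ in place of $\cF_{\tau_n}$. Let $\ve\downarrow0$. Since $\{\zeta>\tau\}\in\cF_\tau$, we get $\bbI_{\{\zeta>\tau\}}\le1-c$, that is, $\zeta\le\tau$.
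\end{proof}

\subsection{The zero-one law}
\begin{proof}[Proof of Theorem~\ref{thm:01}]
If $f(0)=0$, Proposition~\ref{prop:density} gives, for every initial profile,
\begin{equation}\label{eq:potential}
\bbE[A_r(f)]\le C\sqrt r\int_0^1f(y)y^{\kappa-1}\dd y,\qquad r\le1.
\end{equation}
For (i), choose $r$ so that the right side is at most $1/(2k)$. By the Markov property $\bbE[A_r(f)^j]\le j!(2k)^{-j}$, so $\bbE[e^{kA_r(f)}]\le2$; this is Khasminskii's argument. Iterating over intervals of length $r$ proves (i). Part (iii), and the case $f(0)=\infty$ of (ii), follow from Proposition~\ref{prop:zero}.

Suppose now that $f(y)y^{\kappa-1}$ is not integrable at $0$. We show that a profile with zeros has a chance much larger than $r$ of making $A(f)$ infinite within time $r$. There are of order $1/r$ such trials in any time interval.

Let $\cB_s$ be the set of profiles $v$ with $\min_xG_s(v,x)\le1$ and $\max_xG_s(v,x)\ge2$, and put
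\[
\chi_r(v)=\frac1r\int_{r/2}^r\bbI_{\{v\in\cB_s\}}\dd s.
\]
Lemma~\ref{lem:PDE} and \eqref{eq:tail} give $|\partial_xG_s|\le C\ell(s)s^{-1/2}(G_s+1)$. For $v\in\cB_s$, the set $\{x:1\le G_s(v,x)\le2\}$ therefore has measure at least $c\sqrt s/\ell(s)$.

Choose bounded functions $0\le f_n\le f/n$, vanishing outside $(0,1/n)$, with $\int f_n(y)y^{\kappa-1}\dd y=1$. By Proposition~\ref{prop:density}, Fatou's lemma and Proposition~\ref{prop:laplace}(c), for small $r$ and any initial profile,
\[
\liminf_{n\to\infty}\bbE[A_r(f_n)]\ge\int_0^r\!\!\int_\bbT w(s,x)\dd x\dd s\ge c\,r^{(3-\kappa)/2}\ell(r)^{-1}\chi_r(u_0).
\]
By the Markov property and \eqref{eq:potential}, $\bbE[A_r(f_n)^2]\le C\sqrt r\,\bbE[A_r(f_n)]$. The Paley--Zygmund inequality shows that $A_r(f_n)$ exceeds half its mean with probability at least $c\,\bbE[A_r(f_n)]/\sqrt r$. Since $A_r(f)\ge nA_r(f_n)$, letting $n\to\infty$ gives
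\begin{equation}\label{eq:trial}
\bbP(A_r(f)=\infty)\ge c\,r^{1-\kappa/2}\ell(r)^{-1}\chi_r(u_0).
\end{equation}

Fix $t$ and let $D=\{A_t(f)<\infty\}$. The events $\{A_s(f)<\infty,\ A_{s+r}(f)=\infty\}$ are disjoint as $s$ runs through an arithmetic progression of step $r$. So the integral of their probabilities over $s$ is at most $r$. By \eqref{eq:trial} and the Markov property,
\begin{equation}\label{eq:trials}
\int_0^{t-r}\bbE[\chi_r(u_s);D]\dd s\le Cr^{\kappa/2}\ell(r)\longrightarrow0\qquad\text{as }r\downarrow0.
\end{equation}

For $t'>0$, let $D_{t'}$ be the event that both $\{x:u_{t'}(x)=0\}$ and its complement have positive measure. By Proposition~\ref{prop:laplace}(a) and martingale convergence, as $s\downarrow0$,
\[
e^{-G_s(u_{t'-s},x)}=\bbP(u_{t'}(x)=0\mid\cF_{t'-s})+O(s^{1/4})\longrightarrow\bbI_{\{u_{t'}(x)=0\}}
\]
in $L^1(\bbP\otimes\dd x)$. Hence $\bbP(D_{t'}\cap\{u_{t'-s}\notin\cB_s\})\to0$. The left side of \eqref{eq:trials} is at least
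\[
\int_r^{t-r}\frac1r\int_{r/2}^r\bbP(D\cap\{u_{t'-s}\in\cB_s\})\dd s\dd t',
\]
so Fatou's lemma gives $\int_0^t\bbP(D\cap D_{t'})\dd t'=0$. This says that $\zeta\ge t$ almost surely on $D$. As $\zeta=T_0$, part (ii) follows.
\end{proof}

\section{Parameter estimation}\label{sec:inference}
Suppose that $u$ is observed on $[0,t]\times\bbT$ and has drift \eqref{eq:drift}. Let $M^\circ$ denote $M^b$ with $b=0$, so that formally $\dd M^\circ=(\partial_tu-\frac12\partial_x^2u)\dd x\dd t$. As explained in Section~\ref{sec:prelim}, integrals against $M^\circ$ are limits in probability of statistics that do not involve $\theta$. Whenever the denominators are positive, define
\[
\widehat\alpha_t=\frac{2\int_0^t\!\int_\bbT\bbI_{\{u=0\}}\dd M^\circ}{A_t(\bbI_{\{0\}})},\qquad
\widehat\beta_t=-\frac{2\int_0^t\!\int_\bbT\bbI_{\{u=1\}}\dd M^\circ}{A_t(\bbI_{\{1\}})}.
\]
Maximising \eqref{eq:Z} over $\gamma$, with these values for the mutation parameters, gives
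\[
\widehat\gamma_t=\frac{2\int_0^t\!\int_\bbT\eta(u)\dd M^\circ-\int_0^t\!\int_\bbT\eta(u)\big[\widehat\alpha_t(1-u)-\widehat\beta_tu\big]\dd x\dd s}{A_t(\sigma^2\eta^2)}.
\]

\begin{theorem}\label{thm:estimation}
Let the drift be \eqref{eq:drift}.
\begin{enumerate}[(i)]
\item Almost surely, $\widehat\alpha_t=\alpha$ for $t>T_0$ and $\widehat\beta_t=\beta$ for $t>T_1$.
\item If $\alpha,\beta>0$, then $T_0\vee T_1<\infty$ and $\widehat\gamma_t\to\gamma$ almost surely.
\item If $\alpha\beta=0$, then $\gamma$ has no consistent estimator, even when $\alpha$ and $\beta$ are known.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) For $t>T_0$ the denominator of $\widehat\alpha_t$ is positive, by Proposition~\ref{prop:zero}. The martingale part of the numerator vanishes because $\sigma(0)=0$, and what remains is $2b_\theta(0)A_t(\bbI_{\{0\}})$. The argument for $\widehat\beta_t$ is the same.

(ii) For $t>T_0\vee T_1$ we have $\widehat\gamma_t-\gamma=2N_t/\ip N_t$, where $N_t=\int_0^t\!\int\eta(u)\dd M^{b_\theta}$. By Lemma~\ref{lem:feller}(c), both hitting times are finite and $\ip N_\infty=A_\infty(\sigma^2\eta^2)=\infty$. Apply the strong law for continuous martingales.

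(iii) By Table~\ref{tab:S}, the laws for two values of $\gamma$ are equivalent on $\cF_\infty$. Limits in probability under the two laws therefore agree.
\end{proof}

Without space, exact recovery of $\alpha$ in finite time requires $\alpha<1$ \citep{jenkins}. In space there is no such restriction. A selection parameter can also be recovered exactly if rare alleles are favoured strongly enough, as in the following family of drifts considered by \citet{BMS}.

\begin{theorem}
Let $b(y)=\frac12[\alpha(1-y)-\beta y]+\gamma y^q(1-y)$, where $\alpha,\beta\ge0$ and $q>0$ are known and $\gamma\ge0$ is not.
\begin{enumerate}[(i)]
\item If $q>1-\lambda_0$, the laws for different $\gamma$ are equivalent on $\cF_t$ for every finite $t$.
\item If $q\le1-\lambda_0$, they separate at $T_0$ whenever it is finite. Define $\Xi_n$ and $K_n$ by \eqref{eq:stat}, with $h(y)=y^q(1-y)$ and with $b_0$ the drift for $\gamma=0$. Then $\Xi_n/K_n\to\gamma$ in probability on $\{T_0<t\}$.
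\end{enumerate}
\end{theorem}
\begin{proof}
These drifts are admissible. The endpoint $1$ is non-separating. The endpoint $0$ is non-separating exactly when $2q+\kappa>1$, that is, when $q>1-\lambda_0$. Apply Theorem~\ref{thm:main}. In case (ii), $K_n\uparrow H_t=\infty$ on $\{T_0<t\}$, and the convergence follows from \eqref{eq:testerror}.
\end{proof}

\appendix
\section*{Appendix}

\section{The log-Laplace equation}\label{app:PDE}
The spectral argument below follows \citet{MMP} and \citet{hughes}. We repeat it because we need accurate Gaussian tails.

\begin{proof}[Proof of Lemma~\ref{lem:PDE}]
The solution of \eqref{eq:F} satisfies $F(z)\sim c|z|e^{-z^2/2}$ \citep{BPT}. Integrating $(e^{z^2/2}F')'=e^{z^2/2}(F^2-2F)$ gives $|F'|\le C(1+z^2)e^{-z^2/2}$, which is the bound on $\partial_zV^\infty$. By the Feynman--Kac formula, $\lambda e^{-\lambda\sqrt r}p_r\le V_r^\lambda\le\lambda p_r$. Together with monotonicity in $\lambda$ and $V^\lambda\le V^\infty$, this gives both bounds on $V^\lambda$.

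Let $\cL=\frac12\partial_z^2+\frac12z\partial_z+1-F$, acting in $L^2(e^{z^2/2}\dd z)$. Conjugation by $e^{-z^2/2}$ turns it into $\frac12\partial_z^2-\frac12z\partial_z-F+\frac12$. So $\cL$ is self-adjoint with discrete spectrum, and its largest eigenvalue $-\kappa/2$ is simple, with a positive eigenfunction $\psi$. The square-integrable function $g=e^{z^2/4}\psi$ solves $g''=(z^2/4-3/2-\kappa+2F)g$. The Liouville--Green approximation \citep[Ch.~6]{olver} gives $\psi(z)\sim c|z|^{1+\kappa}e^{-z^2/2}$. In particular $p_1+F\le C\psi$ and $\psi\le C\widetilde p_1$.

Put $s=\log(\lambda^2r)$. By scaling, $V_r^\infty(z)-V_r^\lambda(z)=r^{-1}d_s(z/\sqrt r)$, where $d$ does not depend on $\lambda$, $0\le d_s\le F$, and $\partial_sd=\cL d+\frac12d^2$. By Dini's theorem $\|d_s\|_\infty\to0$ as $s\to\infty$. The Feynman--Kac formula gives
\[
d_s\le C\psi\exp\Big(-\frac{\kappa s}2+\frac12\int_0^s\|d_{s'}\|_\infty\dd s'\Big),\qquad s\ge0.
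\]
So $\|d_s\|_\infty$ decays exponentially and is integrable on $[0,\infty)$. Since also $|\partial_rV^\infty_r|\le Cr^{-2}$,
\begin{equation}\label{eq:potentials}
\int_{\lambda^{-2}}^\infty\|V_r^\lambda-V_{r+\rho}^\infty\|_\infty\dd r\le C.
\end{equation}

For $r\le\lambda^{-2}$ the bound on $\Psi$ follows from $\Psi_r^{\lambda,\rho}\le\lambda^{1+\kappa}p_{r+\rho}$. For larger $r$, note that $\psi_r(z)=r^{-1-\kappa/2}\psi(z/\sqrt r)$ solves $\partial_r\psi_r=\frac12\psi_r''-V_r^\infty\psi_r$. We have $\Psi_r^{\lambda,\rho}\le C\psi_{r+\rho}$ at $r=\lambda^{-2}$. By \eqref{eq:potentials} and the Feynman--Kac formula this persists, with a larger constant, for all later $r$. This is the stated bound.

Finally, scaling gives $\Psi_r^{\lambda,0}(z)=r^{-1-\kappa/2}\xi_s(z/\sqrt r)$, where $\partial_s\xi=(\cL+\kappa/2+d_s)\xi$. For $s\ge s'\ge0$,
\[
e^{(s-s')(\cL+\kappa/2)}\xi_{s'}\le\xi_s\le\exp\Big(\int_{s'}^\infty\|d_a\|_\infty\dd a\Big)\,e^{(s-s')(\cL+\kappa/2)}\xi_{s'}.
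\]
As $s\to\infty$, the left side converges in $L^2(e^{z^2/2}\dd z)$, and hence in $L^1(\bbR)$, to the projection $c_{s'}\psi$ of $\xi_{s'}$. The same inequalities show that $c_{s'}$ is positive, nondecreasing and bounded. Letting $s'\to\infty$ gives $\xi_s\to c_\infty\psi$ in $L^1(\bbR)$, with $c_\infty>0$. Thus $\Psi_r^\infty=c_\infty\psi_r\ge cr^{-\kappa/2}V_r^\infty$.
\end{proof}

\section{The one-point density}\label{app:density}
We approximate the last part of the evolution by a Gaussian step, as in \citet{FP}. The additional requirement here is that every error be small relative to the probability of being near the level in question.

\begin{proof}[Proof of Proposition~\ref{prop:density}]
By symmetry it suffices to work near a level $a\in(0,1/2]$. Put $Y=u_t(x)$, $I_k=[a-ka/8,a+ka/8]$, and
\[
t_0=a^2\wedge\frac t{\ell(t)},\qquad\omega=(a\sqrt{t_0})^{1/2},\qquad\Theta=\ell(t)a^\kappa(t+a^2)^{-\kappa/2}.
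\]
Then $\sqrt{t_0}\le\omega\le a$. Proposition~\ref{prop:laplace}(b) with $\lambda=1/a$ gives
\begin{equation}\label{eq:window}
\bbP(Y\in I_4)\le C\Theta,\qquad\bbE[P_\rho u_t(x);\,Y\in I_4]\le Ca\Theta\quad(0\le\rho\le t_0).
\end{equation}
Let $\ve>0$ be smaller than a suitable constant. Set $r=\ve t_0$, $v=u_{t-r}$ and $\mu=P_rv(x)$, and define
\[
Y_\ve=\mu+\int_{t-r}^t\!\int_\bbT q_{t-s}(x-z)\,\sigma(P_{s-t+r}v(z))\,W(\dd s,\dd z).
\]
Given $\cF_{t-r}$, this is Gaussian with mean $\mu$ and variance
\[
\Sigma^2=\int_0^r\!\!\int_\bbT q_s(x-z)^2\sigma^2(P_{r-s}v(z))\dd z\dd s.
\]
We use it on the $\cF_{t-r}$-measurable event $E=\{\mu\in I_3,\ P_{2r}v(x)\le a\ve^{-2}\}$.

\emph{Step 1: the event $E$.} We claim that
\begin{equation}\label{eq:good}
\bbP(E)\le C\Theta,\qquad\bbP(Y\in I_2,\ E^c)\le C\ve^2\Theta.
\end{equation}
Consider $X_s=P_{t-s}u_s(x)$ on $[t-r,t]$. Since $r^{1/4}\le\ve^{1/4}\sqrt a$, Lemma~\ref{lem:conc} shows that after its first visit to $I_3$ it moves by $a/8$ with conditional probability at most $\ve^2$. So it visits $I_3$ with probability at most $2\bbP(Y\in I_4)\le C\Theta$. This proves the first bound, and also that $\bbP(Y\in I_2,\mu\notin I_3)\le C\ve^2\Theta$. If $\mu\in I_3$ but $P_{2r}v(x)>a\ve^{-2}$, apply Lemma~\ref{lem:conc} at $(t+r,x)$ as well. With conditional probability at least $1/2$ we have both $Y\in I_4$ and $P_ru_t(x)\ge a\ve^{-2}/2$. By \eqref{eq:window} with $\rho=r$, this case has probability at most $C\ve^2\Theta$.

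\emph{Step 2: the variance.} Let $s\le\ve^{1/2}r$ and $|z-x|\le\sqrt s$. If $|z'-x|\le\ve^{-1/8}\sqrt r$, then $p_{r-s}(z-z')/p_r(x-z')=1+O(\ve^{1/8})$. For other $z'\in\bbR$, both kernels are at most $\ve^3p_{2r}(x-z')$. On $E$ we therefore have $|P_{r-s}v(z)-\mu|\le C\ve^{1/8}a$, so $P_{r-s}v(z)\in I_4$, where $\sigma^2\ge a/8$. Restricting the integral for $\Sigma^2$ to these $(s,z)$ gives
\begin{equation}\label{eq:variance}
\Sigma\ge c\,\ve^{3/8}\omega\qquad\text{on }E.
\end{equation}

\emph{Step 3: the error.} We have $|\sigma(y)-\sigma(y')|\le|\sqrt y-\sqrt{y'}|+|\sqrt{1-y}-\sqrt{1-y'}|$. By Lemma~\ref{lem:conc} and its mirror image, $\sigma(u_s(z))-\sigma(P_{s-t+r}v(z))$ has $L^n$ norm at most $C_nr^{1/4}$, conditionally on $\cF_{t-r}$. By the mild form and the Burkholder and Minkowski inequalities, $Y-Y_\ve$ has conditional $L^n$ norm at most $C_n\sqrt r\le C_n\ve^{1/2}\omega$. Put $L=\ve^{7/16}\omega$, a length between this error and the width \eqref{eq:variance}. Taking $n=64$ and using \eqref{eq:good},
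\begin{equation}\label{eq:error}
\bbP(E,\ |Y-Y_\ve|>\ve^{1/32}L)\le C\ve^2\Theta.
\end{equation}

\emph{Step 4: comparison of scales.} Let $g(y)=\bbE[p_{\Sigma^2}(y-\mu);E]$, the density of $Y_\ve$ on $E$. If $|y-y'|\le4L$, then $|y-y'|\le C\ve^{1/16}\Sigma$ on $E$. Considering separately whether $|y-\mu|$ is smaller or larger than $\ve^{-1/32}\Sigma$ gives
\[
g(y')\le(1+C\ve^{1/32})g(y)+C\ve\,\Theta/\omega.
\]
For an interval $J\subseteq I_2$ write $\bar\pi(J)=\bbP(Y\in J)/|J|$. Suppose $L/2\le|J|\le L$ and $y\in J$. Enlarge and shrink $J$ by $\ve^{1/32}L$ at each end, and use \eqref{eq:good}, \eqref{eq:error} and the last display. The result is
\[
\bar\pi(J)=(1+O(\ve^{1/32}))g(y)+O(\ve\,\Theta/\omega).
\]
Consequently, for every $L\le c\omega$ and any two intersecting intervals $J,J'\subseteq I_2$ with lengths in $[L/2,L]$,
\begin{equation}\label{eq:scales}
|\bar\pi(J)-\bar\pi(J')|\le C(L/\omega)^{1/14}\big(\bar\pi(J)+\Theta/\omega\big).
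\end{equation}
At the scale $L=c\omega$ we have $\bar\pi(J)\le C\Theta/\omega$, by \eqref{eq:window}. The factors $(L/\omega)^{1/14}$ are summable under repeated halving, so this bound holds at all smaller scales. By \eqref{eq:scales} again, the averages converge uniformly to a density $\pi=\pi_{t,x}$ on $I_1$, with
\begin{equation}\label{eq:holder}
\pi(y)\le C\frac\Theta\omega,\qquad|\pi(y)-\pi(y')|\le C\frac\Theta\omega\Big(\frac{|y-y'|}\omega\Big)^{1/14}.
\end{equation}
Checking the two possible values of $t_0$ gives
\[
\Theta/\omega\le Ca^{\kappa-1}\ell(t)^{5/4}(t^{-1/4}+t^{-\kappa/2})\le Ct^{-1/2}a^{\kappa-1},
\]
which proves the upper bound.

Finally, Proposition~\ref{prop:laplace}(c) and Karamata's Tauberian theorem give
\[
\int_0^ay\pi(y)\dd y=\frac{w(t,x)+o(1)}{1+\kappa}\,a^{1+\kappa},\qquad a\downarrow0.
\]
So for fixed small $\ve'>0$, the quantity $(\ve'a^{1+\kappa})^{-1}\int_a^{(1+\ve')a}y\pi(y)\dd y$ tends to $(1+O(\ve'))w(t,x)$. For small $a$ we have $\omega=a$, and by \eqref{eq:holder} this quantity differs from $a^{1-\kappa}\pi(a)$ by at most $Ct^{-1/2}(\ve')^{1/14}$. Let $a\downarrow0$ and then $\ve'\downarrow0$.
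\end{proof}

\section{Accessibility and fixation}\label{app:feller}
Fixation on the circle is studied in much greater depth, for the Fisher--KPP drift, by \citet{FT}.

\begin{proof}[Proof of Lemma~\ref{lem:feller}]
We first show that, for $\ve,\ve',t>0$,
\begin{equation}\label{eq:reach}
\inf_{u_0:\,m_0\le1-\ve}\bbP(m_s<\ve'\text{ for some }s\le t)>0.
\end{equation}
We may assume that $\ve'<\ve/2$, $t\le1$ and $Bt\le\ve/4$. Let $Q_s=A_s(\sigma^2)$, and let $\bbQ$ have density $\exp(-kM^b_t(1)-k^2Q_t/2)$ with respect to $\bbP$. This density has second moment at most $e^{k^2/4}$. Under $\bbQ$ the drift is $b-k\sigma^2$, and
\[
m_s=m_0+\int_0^s\ip{b(u_{s'}),1}\dd s'-kQ_s+N_s,\qquad\ip N=Q,
\]
for a martingale $N$. Hence $\bbE_\bbQ[Q_t]\le2/k$. By the exponential martingale inequality, $m\le1-\ve/2$ on $[0,t]$ with $\bbQ$-probability at least $1-e^{-k\ve/2}$.

Let $\rho=k^{-1/2}\le t/2$. The function $P_\rho u_s$ takes the value $m_s$ and has Lipschitz constant at most $\rho^{-1/2}$. If $m_s\in[\ve',1-\ve']$, then for some $c'>0$ depending on $\ve'$,
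\[
c'\sqrt\rho\le\ip{\sigma^2(P_\rho u_s),1}\le\ip{\sigma^2(u_{s+\rho}),1}+\|u_{s+\rho}-P_\rho u_s\|_{L^1}.
\]
Integrate the right side over $s\in[0,t/2]$ and take $\bbQ$-expectations. The first term contributes at most $2/k$. In the mild form of the second, the drift contributes at most $\rho(B+k\bbE_\bbQ[Q_t])$ and the noise at most $C(\bbE_\bbQ[Q_t])^{1/2}$. The total is $O(k^{-1/2})$. So $m$ stays in $[\ve',1-\ve']$ throughout $[0,t/2]$ with $\bbQ$-probability $O(k^{-1/4})$. For a large fixed $k$, the event in \eqref{eq:reach} thus has $\bbQ$-probability at least $1/2$. The Cauchy--Schwarz inequality proves \eqref{eq:reach}.

(a) By \eqref{eq:reach} and \eqref{eq:smallmass}, $\bbP(\tau_n\le t/2)>0$ for each $n$. Apply \eqref{eq:hole} with $n$ large, and recall that $T_0\le\zeta$.

Now let $b$ be Lipschitz, and allow constants to depend on $b$. We use two observations and their mirror images.

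First, if $b(1)<0$, then $\frac{\dd}{\dd s}\bbE[1-m_s]\ge|b(1)|-C\bbE[1-m_s]$. So $\bbP(m_1\le1-c)\ge c$ from every initial profile.

Second, if $b(0)=0$ and $m_0$ is small enough, then $\bbP(m_1=0)\ge1/2$. To see this, fix a small $r$ such that $\sup_{s\le2r}\|u_s-P_su_0\|_\infty\le1/4$ with probability at least $3/4$. If $m_0\le\sqrt r/8$, then on this event $u\le1/2$ throughout $[r,2r]$. While $u\le1/2$, the process $m$ has drift at most $Cm$ and rate of quadratic variation at least $m/2$. For small $r$ and $\ve$, the process $\exp(-8m_s/(2r-s+\ve))$ is therefore a submartingale on $[r,2r]$ until $u$ first exceeds $1/2$. Letting $\ve\downarrow0$ gives $\bbP(m_{2r}=0)\ge3/4-8\bbE[m_r]/r\ge3/4-Cm_0/r$. The profile $0$ is absorbing, by uniqueness.

(b) These observations and \eqref{eq:reach} show that the probability of absorption by time $3$ is bounded below, uniformly in the initial profile. Apply the Markov property.

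(c) By the first observation, \eqref{eq:reach} and their mirror images, $m$ comes arbitrarily close to both $0$ and $1$ at arbitrarily large times. So $u$ visits each $O_n$ at arbitrarily large times. By \eqref{eq:hole}, the strong Markov property and the conditional Borel--Cantelli lemma, $T_0<\infty$. Likewise $T_1<\infty$.

Choose $y_0\in(0,1)$ and $\ve>0$ such that $f$ is bounded away from zero on $[y_0-2\ve,y_0+2\ve]$. Fix $r$ so small that $\bbP(|u_s(x)-P_su_0(x)|>\ve)\le1/2$ for all $s\le r$, $x$ and $u_0$. If $m_0=y_0$, then $P_ru_0$ takes the value $y_0$. Hence $|P_su_0(x)-y_0|\le\ve$ on a box in $[0,r]\times\bbT$ whose size depends only on $r$ and $\ve$. It follows that $\bbP(A_r(f)\ge c')\ge c'$, for some $c'>0$ which is the same for all such $u_0$. Since $m$ equals $y_0$ at arbitrarily large times, the conditional Borel--Cantelli lemma gives $A_\infty(f)=\infty$.
\end{proof}

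\begin{thebibliography}{99}
\bibitem[Barnes et~al.(2024)]{BMS}
C.~Barnes, L.~Mytnik and Z.~Sun. Wright--Fisher stochastic heat equations with irregular drifts. arXiv:2402.11160, 2024.

\bibitem[Brezis et~al.(1986)]{BPT}
H.~Brezis, L.~A. Peletier and D.~Terman. A very singular solution of the heat equation with absorption. \emph{Archive for Rational Mechanics and Analysis}, 95:185--209, 1986.

\bibitem[Cherny and Urusov(2006)]{CU06}
A.~Cherny and M.~Urusov. On the absolute continuity and singularity of measures on filtered spaces: separating times. In \emph{From Stochastic Calculus to Mathematical Finance}, pages 125--168. Springer, 2006.

\bibitem[Criens(2021)]{criens}
D.~Criens. On absolute continuity and singularity of multidimensional diffusions. \emph{Electronic Journal of Probability}, 26:1--26, 2021.

\bibitem[Criens and Urusov(2026)]{CU26}
D.~Criens and M.~Urusov. Separating times for one-dimensional general diffusions. \emph{Annals of Applied Probability}, 36(1):1--45, 2026.

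\bibitem[Dawson(1978)]{dawson}
D.~A. Dawson. Geostochastic calculus. \emph{Canadian Journal of Statistics}, 6(2):143--168, 1978.

\bibitem[Fan and Tough(2023)]{FT}
W.-T.~L. Fan and O.~Tough. Quasi-stationary behavior of the stochastic FKPP equation on the circle. arXiv:2309.10998, 2023.

\bibitem[Fournier and Printems(2010)]{FP}
N.~Fournier and J.~Printems. Absolute continuity for some one-dimensional processes. \emph{Bernoulli}, 16(2):343--360, 2010.

\bibitem[Hughes(2019)]{hughes}
T.~Hughes. A boundary local time for one-dimensional super-Brownian motion and applications. \emph{Electronic Journal of Probability}, 24, 2019.

\bibitem[Hughes and Perkins(2019)]{HP}
T.~Hughes and E.~Perkins. On the boundary of the zero set of super-Brownian motion and its local time. \emph{Annales de l'Institut Henri Poincar\'e, Probabilit\'es et Statistiques}, 55(4):2395--2422, 2019.

\bibitem[Jacod(1979)]{jacod}
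J.~Jacod. \emph{Calcul stochastique et probl\`emes de martingales}. Lecture Notes in Mathematics 714. Springer, 1979.

\bibitem[Jacod and Shiryaev(2003)]{JS}
J.~Jacod and A.~N. Shiryaev. \emph{Limit Theorems for Stochastic Processes}. Springer, 2nd edition, 2003.

\bibitem[Jenkins(2024)]{jenkins}
P.~A. Jenkins. The mutual arrangement of Wright--Fisher diffusion path measures and its impact on parameter estimation. arXiv:2410.15955, 2024.

\bibitem[Kamin and Peletier(1985)]{KP}
S.~Kamin and L.~A. Peletier. Singular solutions of the heat equation with absorption. \emph{Proceedings of the American Mathematical Society}, 95:205--210, 1985.

\bibitem[Koskela and Tough(2026)]{KT}
J.~Koskela and O.~Tough. Well-posedness for Wright--Fisher SPDEs with measurable drift. arXiv:2609.23518, 2026.

\bibitem[Mueller et~al.(2017)]{MMP}
C.~Mueller, L.~Mytnik and E.~Perkins. On the boundary of the support of super-Brownian motion. \emph{Annals of Probability}, 45(6A):3481--3534, 2017.

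\bibitem[Mueller et~al.(2021)]{MMR}
C.~Mueller, L.~Mytnik and L.~Ryzhik. The speed of a random front for stochastic reaction-diffusion equations with strong noise. \emph{Communications in Mathematical Physics}, 384:699--732, 2021.

\bibitem[Olver(1974)]{olver}
F.~W.~J. Olver. \emph{Asymptotics and Special Functions}. Academic Press, 1974.

\bibitem[Shiga(1988)]{shiga}
T.~Shiga. Stepping stone models in population genetics and population dynamics. In \emph{Stochastic Processes in Physics and Engineering}, pages 345--355. Reidel, 1988.

\bibitem[Tribe(1995)]{tribe}
R.~Tribe. Large time behavior of interface solutions to the heat equation with Fisher--Wright white noise. \emph{Probability Theory and Related Fields}, 102:289--311, 1995.

\bibitem[Walsh(1986)]{walsh}
J.~B. Walsh. An introduction to stochastic partial differential equations. In \emph{\'Ecole d'\'Et\'e de Probabilit\'es de Saint-Flour XIV}, Lecture Notes in Mathematics 1180, pages 265--439. Springer, 1986.
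\end{thebibliography}

\end{document}
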